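\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bx}{\mathrm{box}}

\begin{document}

\title{The end of the liquid-vapor coexistence line in a continuum particle system with slowly decaying attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how a line of first-order transitions ends, for identical classical particles in $\R^d$, $d\ge2$, with a radial hard-core pair potential whose attractive tail decays like $r^{-d-s}$, $0<s<1$. For every such potential we prove an infrared bound at all temperatures, without assuming reflection positivity or any smallness. It follows that a miscibility gap always survives a small change of the temperature.

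We then construct a potential of this kind whose coexistence line ends. The pressure is analytic along a path joining the two sides of the transition, and the miscibility gap closes at a critical temperature. There the density jump tends to zero, unless a whole interval of pure phases coexists. We exclude this last alternative for almost every choice of an arbitrarily weak three-body correction. This gives a critical point in a one-component, Euclidean-invariant fluid with no symmetry between the phases.

The infrared bound comes from comparing the fluid, on every large scale, with a boxed system which is reflection positive.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1869, Andrews \cite{andrews} published his measurements on carbon dioxide under the title ``On the continuity of the gaseous and liquid states of matter''. He had found that the line along which liquid and vapor coexist comes to an end. The two densities approach each other and meet at a critical point, and by going around that point one turns vapor into liquid with no discontinuity. Rigorous work on continuum fluids has concentrated on showing that the coexistence line exists. This paper is about how it ends.

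To state the question, let $H$ be the energy of a configuration, $\beta=1/T$ the inverse temperature and $\lambda$ the chemical potential. The pressure (multiplied by $\beta$) is
\begin{equation}
P(\beta,\lambda):=\lim_{\Lambda\uparrow\R^d}\frac1{|\Lambda|}\log\sum_{n\ge0}\frac1{n!}\int_{\Lambda^n}e^{-\beta[H(x_1,\dots,x_n)-\lambda n]}\dd x_1\cdots\dd x_n .
\end{equation}
Let $\rho_-\le\rho_+$ be its left and right derivatives with respect to $\beta\lambda$ at fixed $\beta$. A liquid-vapor transition is a point at which $\rho_-<\rho_+$. By a \emph{critical point} we mean a limit of such points at which $\rho_-=\rho_+$.

Convexity only tells us that $\rho_+-\rho_-$ is upper semicontinuous, so a coexistence line could stop while the jump is still positive. This does happen for the one-dimensional lattice gas with $r^{-2}$ attraction \cite{accn}. Two things therefore have to be proved: that the line ends, and that it cannot end abruptly.

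\subsection{History of the problem}

\paragraph{Origin of the problem}
Van der Waals \cite{vdw} explained Andrews' findings by treating the attraction between molecules as a mean field. His theory was derived by Kac, Uhlenbeck and Hemmer \cite{kuh} and by Lebowitz and Penrose \cite{lp} in the limit where the range of the attraction tends to infinity. That limit gives no information about the critical point of any fixed potential, since close to the critical point the density jump is smaller than the error of the approximation.

\paragraph{Mathematical state of the art}
Phase coexistence in the continuum was proved by Ruelle \cite{ruelle} for the model of Widom and Rowlinson \cite{wr}, using the symmetry between its two species; see also \cite{cck,gh}. Without symmetry, it was proved by Johansson \cite{johansson} in one dimension with slowly decaying attraction, by Lebowitz, Mazel and Presutti \cite{lmp} with a long-range four-body repulsion, and by Dereudre and Renaud-Chan \cite{dr1,dr2} for saturated interactions. He, Jauslin, Lebowitz and Peled \cite{hjlp} obtained it for a pair interaction adapted to a fixed partition of space into boxes, which makes the model reflection positive. Two recent preprints \cite{oa1,oa2} construct radial pair potentials in $\R^3$ with a first-order transition in the temperature; the potential in \cite{oa2} decays like $r^{-3-1/32}$.

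These results concern the existence of a transition. Continuity at the end of a coexistence line is known for Ising ferromagnets, where Aizenman, Duminil-Copin and Sidoravicius \cite{ads} combined the infrared bound of \cite{fss,fils} with random currents. The spin-flip symmetry is essential there. We know of no corresponding result for a continuum fluid without symmetry.

\paragraph{The present work}
We use a boxed system, in the spirit of \cite{hjlp}, as a tool for studying a fluid that is invariant under all translations and rotations. Emptying thin corridors around boxes of side $\ell$ makes the fluid reflection positive, and changes its free energy density by $O(\ell^{-1})$. A tail $-r^{-d-s}$ charges an energy density of order $\ell^{-s}$ for fluctuations of wavelength $\ell$. Since $s<1$, the second quantity dominates, and a form of the infrared bound carries over to the original fluid. This prevents an abrupt end. To show that the line does end, we design a short-range potential under which the particles associate into molecules that imitate a Widom--Rowlinson mixture.

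\subsection{The model}

\subsubsection{Formal description}\label{sec:model}

Fix $d\ge2$ and $0<s<1$. The pair potential is
\begin{equation}\label{eq:u}
u(x)=v(|x|)-J(x),\qquad J(x):=\epsilon R^{-d}\min\big\{1,(R/|x|)^{d+s}\big\},
\end{equation}
with $\epsilon>0$ and $R\ge1$. The function $v:[0,\infty)\to\R\cup\{+\infty\}$ is measurable, equals $+\infty$ near $0$, vanishes on $[1,\infty)$, and is bounded on the set where it is finite. After a change of length unit, this covers every radial hard-core potential that is bounded outside the core and equals $-A|x|^{-d-s}$, $A>0$, at large distances. Such potentials are superstable and tempered.

We identify a configuration $\omega$ with its counting measure. Fix a smooth radial probability density $\psi$ supported in the unit ball. Put $\psi_L:=L^{-d}\psi(\cdot/L)$ and define the local density $\rho_L:=\psi_L*\omega$. We allow a correction to the pair energy:
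\begin{equation}\label{eq:H}
H(\omega):=\sum_{\{x,y\}\subset\omega}u(x-y)+\sum_{L=1}^\infty\int\big(\theta_{L,2}\,\rho_L(x)^2+\theta_{L,3}\,\rho_L(x)^3\big)\dd x .
\end{equation}
Here $\theta$ belongs to $\Theta_\tau:=\prod_{L\ge1}[-\tau e^{-L},\tau e^{-L}]^2$, with $0<\tau\le1$. The correction is Euclidean invariant, decays exponentially, and involves at most three particles at a time. The choice $\theta=0$ is the pure pair potential. ``Almost every $\theta$'' refers to the product of uniform distributions on $\Theta_\tau$.

For a random configuration in a bounded set $V$, let $I_V$ be its relative entropy with respect to $\sum_n\frac1{n!}\dd x_1\cdots\dd x_n$. Then $I_V\ge-|V|$, and $I_V$ is superadditive in $V$. Conditioning on a variable with $n$ values increases $I_V$ by at most $\log n$ on average. For a translation-invariant law $\nu$, let
\[
F(\nu):=\beta\big(e(\nu)-\lambda\rho(\nu)\big)+I(\nu),
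\]
where $e$, $\rho$ and $I$ are the energy, particle number and relative entropy per unit volume. The minimizers of $F$ are the \emph{equilibrium states}, and the ergodic ones are the \emph{pure phases}. We use the following standard facts about hard-core systems with summable interactions \cite{gms,georgii,israel}.
\begin{enumerate}
\item $P=-\min F$, and the ergodic components of an equilibrium state are pure phases.
\item $\rho_-$ and $\rho_+$ are the smallest and the largest density of a pure phase.
\item If $(\beta_n,\lambda_n)\to(\beta,\lambda)$, then any corresponding sequence of equilibrium states has a subsequence that converges, on bounded local observables, to an equilibrium state at $(\beta,\lambda)$.
\end{enumerate}

\begin{definition}
Let $\cR(\beta,\lambda)$ be the set of densities of pure phases. There is a \emph{miscibility gap} at $(\beta,\lambda)$, containing $\rho$, if $\rho_-<\rho<\rho_+$ and $\rho\notin\cR(\beta,\lambda)$.
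\end{definition}

Thus a fluid whose density lies in a miscibility gap must separate into phases.

\subsubsection{Main results}

\begin{theorem}\label{thm:main}
For every $d\ge2$ and $0<s<1$ there are a potential \eqref{eq:u}, a number $\tau>0$, and a region
\[
D=\{(T,\lambda):T_0\le T\le T_1,\ \lambda_-(T)\le\lambda\le\lambda_+(T)\},
\]
with $\lambda_-<\lambda_+$ continuous, such that the following hold for every $\theta\in\Theta_\tau$, including $\theta=0$.
\begin{enumerate}
\item The pressure is real analytic near the three sides $\lambda=\lambda_-(T)$, $T=T_0$ and $\lambda=\lambda_+(T)$ of $D$.
\item There is $T_c\in(T_0,T_1)$ such that $D$ contains a miscibility gap at every temperature in $(T_c,T_1]$, and none at $T_c$.
\item One of the following occurs.
\begin{enumerate}
\item[(a)] The density is continuous on the isotherm $T=T_c$ of $D$, and
\begin{equation}\label{eq:vanish}
\lim_{T\downarrow T_c}\ \max_{\lambda_-(T)\le\lambda\le\lambda_+(T)}(\rho_+-\rho_-)=0 .
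\end{equation}
In particular, there is a critical point at temperature $T_c$.
\item[(b)] At some point of that isotherm, $\cR$ is an interval of positive length.
\end{enumerate}
\end{enumerate}
For almost every $\theta\in\Theta_\tau$, alternative (a) holds. The number $\tau$ may be taken arbitrarily small.
\end{theorem}

The next two theorems hold for \emph{every} potential \eqref{eq:u}. The first says that pure phases are homogeneous beyond a length that stays bounded, even at a critical point.

\begin{theorem}\label{thm:lln}
Fix $v$, $\epsilon$ and a compact set of $(\beta,\lambda)\in(0,\infty)\times\R$. There is $C$ such that, for all $R\ge1$, $\theta\in\Theta_1$ and $L\ge1$, every pure phase of density $\rho$ satisfies
\begin{equation}\label{eq:lln}
\E\,|\rho_L(0)-\rho|^2\le C(R/L)^{1-s}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:stable}
Fix a potential \eqref{eq:u} and $0<\tau\le1$.
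\begin{enumerate}
\item Let $\theta\in\Theta_\tau$. If there is a miscibility gap containing $\rho$ at $(\beta_*,\lambda_*)$, then there is one at every point of a continuous curve $\beta\mapsto(\beta,\lambda(\beta))$ through $(\beta_*,\lambda_*)$, defined on an open interval.
\item For almost every $\theta\in\Theta_\tau$, the set $\cR(\beta,\lambda)$ has at most three elements, for all $(\beta,\lambda)$.
\end{enumerate}
Consequently, for almost every $\theta$, every point with $\rho_-<\rho_+$ is an interior point of a coexistence line.
\end{theorem}

\begin{remark}
We point out what is not proved. For $\theta=0$ we cannot exclude alternative (b). We obtain neither critical exponents nor uniqueness of the state at the critical point. The potential in Theorem \ref{thm:main} is built for the purpose, and its two-phase region lies above $T_c$, whereas in simple fluids it lies below. Finally, $s<1$ is essential to the method, so the Lennard--Jones potential is not covered.
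\end{remark}

\section{The infrared bound}

In this section we prove Theorem \ref{thm:lln}. Constants $c,C$ may depend on $d$, $s$, $v$, $\epsilon$ and the compact set of $(\beta,\lambda)$, but not on $R$ or $\theta$. By the hard core, local densities are bounded, and deleting a particle from an allowed configuration changes $H$ by at most $C$.

\subsection{The boxed system and Gaussian domination}

Let $\ell\ge4R$, and let $\Lambda$ be a cube, regarded as a torus, made of an even number of boxes of side $\ell$ in each direction. For a box $B$, let $x_B$ be its center and $B^\circ$ the set of its points at distance more than $R/2$ from $\partial B$. Particles in two different sets $B^\circ$ have the pair energy $-K$, where
\[
K(x):=\epsilon R^s|x|^{-d-s}.
\]
On the torus we use the periodization of $K$, and write $K(\sigma,\sigma')=\iint K(x-y)\,\sigma(\mathrm dx)\sigma'(\mathrm dy)$. A subscript $B$ on a measure denotes its restriction to $B$. For $\omega\subset\bigcup_BB^\circ$, define
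\[
H^\bx(\omega):=\sum_B\big(H(\omega_B)-\lambda|\omega_B|\big)-\frac12\sum_{B\ne B'}K(\omega_B,\omega_{B'}),
\]
and let $\Xi^\bx$ be the corresponding partition function.

The energy $H^\bx$ differs from $H(\omega)-\lambda|\omega|$ for two reasons. Periodization contributes $o(|\Lambda|)$. The $L$-th correction term in \eqref{eq:H} is altered only within distance $L$ of the faces, which contributes at most $C|\Lambda|\sum_Le^{-L}L/\ell$. Hence
\begin{equation}\label{eq:boxP}
\limsup_{\Lambda\uparrow\R^d}|\Lambda|^{-1}\log\Xi^\bx\le P+C/\ell .
\end{equation}

For a function $h$ equal to a constant $h_B$ on each box, and $x\in B$, put
\[
\cL h(x):=\int_{B^c}K(x-y)\big(h_B-h(y)\big)\dd y,\qquad k_B(x):=\int_{B^c}K(x-y)\dd y .
\]
Note that $k_B\le C$ on $B^\circ$. Also $\int_Bk_B\le C\ell^d(R/\ell)^s$, because $s<1$.

\begin{lemma}\label{lem:GD}
Let $Z(h)$ be the partition function for the energy $H^\bx(\omega)-\langle\omega,\cL h\rangle+\frac12\langle h,\cL h\rangle$. Then $Z(h)\le\Xi^\bx$.
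\end{lemma}

\begin{proof}
We follow \cite{fss,fils}. With $\sigma:=\omega-h\dd x$, the energy equals
\[
\sum_B\Big(H(\omega_B)-\lambda|\omega_B|-h_B\langle\omega_B,k_B\rangle+\tfrac12h_B^2\int_Bk_B\Big)-\frac12\sum_{B\ne B'}K(\sigma_B,\sigma_{B'}).
\]
The single-box terms are covariant under reflections. Let $\vartheta$ be a reflection of the torus in a pair of hyperplanes made of box faces. By scaling, $|x|^{-d-s}$ is a positive multiple of $\int_0^\infty m^{s+1}(-\Delta+m^2)^{-1}(x)\dd m$, and each of these Green functions is reflection positive on the torus. So $K(\sigma,\vartheta\sigma')$ is a positive semidefinite kernel on measures carried by one half of the torus, and so is $e^{\beta K(\sigma,\vartheta\sigma')}$. The Cauchy--Schwarz inequality gives
\[
Z(h)^2\le Z(h^+)Z(h^-),
\]
where $h^\pm$ are the $\vartheta$-symmetric functions that agree with $h$ on the two halves.

Among the functions with values in the range of $h$, take a maximizer of $Z$ with the fewest pairs of adjacent boxes carrying different values. If there were such a pair, we could reflect in the face between them. Both symmetrized functions would be maximizers, and one would have fewer such pairs. So the maximizer is constant, and then $Z=\Xi^\bx$.
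\end{proof}

\subsection{Proof of Theorem \ref{thm:lln}}

Let $\nu$ be a pure phase and let $S$ be its spectral measure, so that $\E|\phi*\omega(0)|^2=\int|\hat\phi|^2\dd S$. Let $c_0>0$ be a small constant. For $0<\kappa\le c_0/(4R)$, put $\ell:=c_0/\kappa$.

Take $\hat\phi(k)=\hat\phi_0(k/\kappa)$, where $\hat\phi_0$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ for $1\le|k|\le2$ and supported in $\frac12\le|k|\le4$. For a small constant $t>0$, the field $g:=t\,\phi*\phi*\omega$ is bounded. Shift the grid of boxes uniformly at random, independently of $\omega$. Let $h_B$ be $g(x_B)$ rounded to a multiple of $R/\ell$, and let $\omega^\circ$ be the restriction of $\omega$ to $\bigcup_{B\subset\Lambda}B^\circ$.

Condition on the grid and on $(h_B)_{B\subset\Lambda}$. Lemma \ref{lem:GD} and the finite-volume Gibbs variational inequality give
\begin{equation}\label{eq:gibbs}
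\beta\,\E\Big[H^\bx(\omega^\circ)-\langle\omega^\circ,\cL h\rangle+\tfrac12\langle h,\cL h\rangle\Big]+\E\, I(\omega^\circ\mid h)\ge-\log\Xi^\bx .
\end{equation}
Emptying the corridors increases energy and entropy by at most $C|\Lambda|R/\ell$. Conditioning on $h$ increases the entropy by at most $|\Lambda|\ell^{-d}\log(C\ell/R)\le C|\Lambda|R/\ell$. Therefore
\[
\beta\,\E H^\bx(\omega^\circ)+\E\,I(\omega^\circ\mid h)\le|\Lambda|\big(F(\nu)+CR/\ell\big)+o(|\Lambda|).
\]
Since $F(\nu)=-P$, we conclude from \eqref{eq:boxP} and \eqref{eq:gibbs} that
\begin{equation}\label{eq:key}
\limsup_{\Lambda\uparrow\R^d}\frac1{|\Lambda|}\E\Big[\langle\omega^\circ,\cL h\rangle-\tfrac12\langle h,\cL h\rangle\Big]\le CR/\ell .
\end{equation}
By the bounds on $k_B$, undoing the rounding changes the left side by at most $CR/\ell$. So \eqref{eq:key} also holds with $h_B=g(x_B)$.

The position of a particle within its box is uniform. Hence the left side of \eqref{eq:key} equals $\int(t\,m_1\hat\phi^2-\frac12t^2m_2\hat\phi^4)\dd S$, where, with $B$ centered at the origin,
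\begin{align*}
m_1(k)&=\ell^{-d}\sum_{B'\ne B}\int_{B^\circ}\!\dd x\int_{B'}\!\dd y\,K(x-y)\big[\cos(k\cdot x)-\cos(k\cdot(x_{B'}-x))\big],\\
m_2(k)&=\ell^{-d}\sum_{B'\ne B}\int_{B}\!\dd x\int_{B'}\!\dd y\,K(x-y)\big[1-\cos(k\cdot x_{B'})\big].
\end{align*}
Let $|k|\ell\le4c_0$. The bound $1-\cos a\le\min\{2,a^2\}$ gives $m_2(k)\le C(R|k|)^s$.

In $m_1$, write the bracket as $[1-\cos(k\cdot(x_{B'}-x))]-[1-\cos(k\cdot x)]$. The first part is nonnegative, and the boxes with $1\le k\cdot x_{B'}\le2$ and $|x_{B'}|\le3/|k|$ contribute at least $c(R|k|)^s$ to it. The second part contributes at most
\[
C(R/\ell)^s(|k|\ell)^2=C(R|k|)^s(|k|\ell)^{2-s}.
\]
So $m_1(k)\ge c(R|k|)^s$ if $c_0$ is small. Choosing $t$ small, \eqref{eq:key} becomes
\[
(R\kappa)^s\,S(\kappa\le|k|\le2\kappa)\le CR\kappa .
\]
Summing over dyadic shells yields the infrared bound
\begin{equation}\label{eq:IR}
S(0<|k|\le\kappa)\le C(R\kappa)^{1-s}.
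\end{equation}
By the hard core, $S(|k|\le\kappa)\le C(1+\kappa^d)$ for all $\kappa$, so \eqref{eq:IR} extends to all $\kappa\le1$. By ergodicity, the left side of \eqref{eq:lln} equals $\int_{k\ne0}|\hat\psi(Lk)|^2\dd S$. The rapid decay of $\hat\psi$ now gives \eqref{eq:lln}. \qed

\section{Miscibility gaps}

\subsection{Proof of Theorem \ref{thm:stable}}

\begin{lemma}\label{lem:closed}
The set $\{(\beta,\lambda,\rho):\rho\in\cR(\beta,\lambda)\}$ is closed in $(0,\infty)\times\R^2$.
\end{lemma}

\begin{proof}
Take pure phases at $(\beta_n,\lambda_n)\to(\beta,\lambda)$ whose densities tend to $\rho$. A subsequential limit is an equilibrium state, and it satisfies \eqref{eq:lln} for every $L$. Letting $L\to\infty$, the ergodic theorem shows that almost all of its ergodic components have density $\rho$.
\end{proof}

\begin{proof}[Proof of Item 1]
By Lemma \ref{lem:closed}, $\rho\notin\cR$ throughout a neighborhood of $(\beta_*,\lambda_*)$. Take $\lambda_1<\lambda_*<\lambda_2$ close to $\lambda_*$. By convexity,
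\[
\rho_+(\beta,\lambda_1)<\rho<\rho_-(\beta,\lambda_2)
\]
at $\beta=\beta_*$. By semicontinuity the same holds for nearby $\beta$. So there is $\lambda(\beta)\in(\lambda_1,\lambda_2)$ at which $\rho_-\le\rho\le\rho_+$. Both inequalities are strict, because $\rho_\pm\in\cR$ and $\rho\notin\cR$. This also makes $\lambda(\beta)$ unique. Continuity follows because $\lambda_1,\lambda_2$ can be arbitrarily close to $\lambda_*$, and the argument applies at each point of the curve.
\end{proof}

Item 2 is a form of the Gibbs phase rule. Deriving such rules from convexity is an old idea; see Wightman's introduction to \cite{israel}. We use the following theorem \cite{zajicek}: for a convex function on an open subset of $\R^n$, the points at which the subdifferential has dimension at least $k$ are covered by countably many Lipschitz images of $\R^{n-k}$.

\begin{proof}[Proof of Item 2]
Let $\mathcal N_L$ be the set of $\theta$ for which, at some $(\beta,\lambda)$, there are four equilibrium states with affinely independent vectors $(\rho,\E\rho_L(0)^2,\E\rho_L(0)^3)$. This is a countable union of compact sets.

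Fix all coordinates of $\theta$ except $\theta_{L,2}$ and $\theta_{L,3}$. The pressure is a convex function of $(\beta,\beta\lambda,-\beta\theta_{L,2},-\beta\theta_{L,3})\in(0,\infty)\times\R^3$. Each equilibrium state gives a subgradient whose last three coordinates form the vector above. So the exceptional parameters lie on countably many Lipschitz curves, and their image in the $(\theta_{L,2},\theta_{L,3})$-plane has zero area. By Fubini's theorem, $\mathcal N_L$ is a null set.

Now suppose that four pure phases with distinct densities coexist. By the ergodic theorem, their vectors converge as $L\to\infty$ to four distinct points of the curve $(\rho,\rho^2,\rho^3)$. Such points are affinely independent. Hence $\theta\in\bigcup_L\mathcal N_L$.
\end{proof}

If $\cR$ is finite and $\rho_-<\rho_+$, there is a miscibility gap. This gives the last assertion of the theorem.

\subsection{A condition for a miscibility gap}

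Fix $v$, $\epsilon$ and $\beta$. Let $P_0(x)$ be the pressure of the potential $v$ alone at $\beta\lambda=x$. Put $\alpha:=\beta\int J$, which does not depend on $R$.

\begin{proposition}\label{prop:gap}
Let $\rho_*\ge0$ and let $\mathcal I$ be a compact interval. Suppose that for each $\lambda\in\mathcal I$ there is $h\in\R$ such that
\begin{equation}\label{eq:nonconvex}
P_0(x+h)>P_0(x)+\rho_*h+\frac{h^2}{2\alpha},\qquad x:=\beta\lambda+\alpha\rho_* .
\end{equation}
If $R$ is large and $\tau$ is small, then $\rho_*\notin\cR(\beta,\lambda)$ for all $\lambda\in\mathcal I$ and $\theta\in\Theta_\tau$.
\end{proposition}

\begin{proof}
We combine the coarse graining of \cite{lp} with Theorem \ref{thm:lln}. Infrared bounds were used in a similar way in \cite{bcc}. Suppose that there are pure phases $\nu$ of density $\rho_*$ along a sequence with $R\to\infty$, $\tau\to0$, and chemical potentials tending to some $\lambda\in\mathcal I$. Put
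\[
\chi(\eta):=\tfrac12\alpha\eta^2-P_0(\beta\lambda+\alpha\eta).
\]
Condition \eqref{eq:nonconvex} says that $\chi(\rho_*+h/\alpha)<\chi(\rho_*)$.

For fixed $\eta\in\R$, let $\nu'$ be a pure phase of the potential $v$ at $x=\beta\lambda+\alpha\eta$, and let $\rho'$ be its density. By the ergodic theorem,
\begin{equation}\label{eq:upper}
\min F\le F(\nu')=-P_0(x)+\alpha\eta\rho'-\tfrac12\alpha\rho'^2+o(1)\le\chi(\eta)+o(1).
\end{equation}

For a lower bound, take a randomly shifted grid whose mesh $\ell$ tends to infinity slowly. Let $\eta(y)$ be the density in the box containing $y$. The $n$-particle partition function of $v$ in a box is at most $\exp(\ell^d(P_0(x)+o(1))-xn)$, uniformly for bounded $x$. We use this with $x=\beta\lambda+\alpha n\ell^{-d}$. Superadditivity of the entropy and conditioning on $n$ show that the part of $F(\nu)$ not involving $J$ is at least
\[
\E\big[\alpha\eta(0)^2-P_0(\beta\lambda+\alpha\eta(0))\big]-o(1).
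\]
The part involving $J$ is $-\frac\beta2\int J(y)\E[\eta(0)\eta(y)]\dd y+o(1)$. Adding the two,
\[
F(\nu)\ge\E\,\chi(\eta(0))+\frac\beta4\int J(y)\,\E|\eta(y)-\eta(0)|^2\dd y-o(1).
\]
By \eqref{eq:upper}, $\E\chi(\eta(0))\to\min\chi$, and the integral tends to zero.

For fixed $A\ge1$ we have $\psi_{AR}\le C_AJ$, so Jensen's inequality gives $\E|\eta(0)-\rho_{AR}(0)|^2\to0$. By Theorem \ref{thm:lln}, $\limsup\E|\eta(0)-\rho_*|^2\le CA^{s-1}$. Since $A$ is arbitrary, $\chi(\rho_*)=\min\chi$, a contradiction.
\end{proof}

\section{A potential with a critical point}

\subsection{The potential and its molecules}

The short-range potential depends on numbers $q,a,\xi,\delta\in(0,1)$ with $4\delta<a$, and on $M>1$. Call a distance $r$ \emph{open} if the fractional part of $r/\xi$ is less than $q$. Let $N$ be the largest number of points of $\R^d$ whose mutual distances all lie in $(1/M,1)$. Then $N\to\infty$ as $M\to\infty$. Define
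\begin{equation}\label{eq:v}
v(r):=\begin{cases}
+\infty& r\le\delta/M\ \text{ or }\ \delta\le r\le a,\\
-E&\delta/M<r<\delta,\\
-N^{-2}\log(1/q)& a<r<1,\ r\text{ open},\\
N^{-1/2}& a<r<1,\ r\text{ not open},\\
0& r\ge1,
\end{cases}
\end{equation}
with $E$ chosen below.

In an allowed configuration, being closer than $\delta$ is an equivalence relation, because $2\delta<a$. We call its classes \emph{molecules}. A molecule is described by its size $n\le N$, its center of mass and its shape. The system with potential $v$ is thus a gas of molecules with activities
\[
z_n=V_n\,\delta^{d(n-1)}\exp\Big(\beta\lambda n+\beta E\binom n2\Big),
\]
where $V_n\in(0,\infty)$ depends only on $n$, $M$ and $d$, and $V_1=1$. Let $b$ be the Boltzmann factor of $v$ between two molecules, set to zero unless all distances between them exceed $a$.

We choose $E$ by the condition $V_N\delta^{d(N-1)}e^{E\binom N2}=1$, and replace $(\beta,\lambda)$ by the coordinates
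\begin{equation}\label{eq:coords}
y:=e^{-(\beta-1)E(N-1)/2},\qquad m:=N(\beta\lambda-\log y).
\end{equation}
Then
\[
z_1=y\,e^{m/N},\qquad z_N=e^m .
\]
For small $\delta$ we have $E>0$, and $y$ is an increasing function of the temperature.

Partition space into cubic \emph{cells} $Q$ of side $1/(3\sqrt d)$. Points in equal or face-adjacent cells are at distance less than $1$. A molecule belongs to the cell containing its center. The number of molecules in a cell is bounded in terms of $a$. If $\beta\le2$, then $0\le b\le q^{-2}$, and $b=1$ when the centers are more than $2$ apart.

\subsection{The limiting mixture}

We compare the gas of molecules with a mixture of two species, of activities $y$ and $e^m$. Its Boltzmann factor at distance $r$ is
\[
\bar b:=\begin{cases}0&r\le a,\\ q& a<r<1\text{ and the species differ},\\ 1&\text{otherwise.}\end{cases}
\]
Let $\bar P(y,m)$ be its pressure. The following is the random-cluster argument of \cite{cck,gh}. We include it because we need uniformity in $a$.

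\begin{lemma}\label{lem:kink}
There are $q$, $Z$ and $a_0$, depending only on $d$, such that for $a\le a_0$ the function $\bar P(Z,\cdot)$ is not differentiable at $m_*:=\log Z$.
\end{lemma}

\begin{proof}
Give both species the activity $Z$, in a large cube $\Lambda$. Given the positions, the species labels form an Ising ferromagnet on the graph joining points closer than $1$. Its random-cluster representation dominates independent bond percolation with parameter $p=(1-q)/(1+q)$ \cite{grimmett}. For small $q$, this percolation connects a complete graph of any size with probability at least $\frac12$.

The points within distance $1$ of a given $x$ split into at most $k=k(d)$ cliques. So they all carry the same label with probability at least $4^{-k}$. It follows that adding a point at $x$, if the hard core permits it, multiplies the weight of the positions by at least $4^{-k}Z$. Hence, for small $a$, a cell is empty with conditional probability at most $(1+cZ)^{-1}$, whatever the positions outside it, where $c=c(d)$.

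Choose one point in each occupied cell. These points, and the bonds between those in adjacent cells, dominate independent site-bond percolation on the cells. Its parameters are close to $1$ when $q$ is small and $Z$ is large. By the Peierls argument, any two cells are then connected with probability at least $\frac12$. The numbers $n,n'$ of particles of the two species therefore satisfy $\E(n-n')^2\ge c|\Lambda|^2$.

Since $|n-n'|/|\Lambda|$ is bounded, multiplying the two activities by $e^{h}$ and $e^{-h}$ raises the pressure by at least $c'|h|$, with $c'>0$. So the subdifferential of the pressure, as a function of the two log-activities, contains a point off the diagonal. It is also symmetric under exchange of the coordinates. Its projection on the second coordinate is therefore not a single point.
\end{proof}

From now on $q$ and $Z$ are fixed. Constants written $C_a$ may depend on $a$ and on a fixed compact set $\mathcal C$ of values of $(y,m)$, but not on $M$, $\xi$ or $\delta$.

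\subsection{Comparison with the mixture}

Define $\bar b$ for two molecules by using the distance between their centers, and regarding different sizes as different species. Let $\mathrm dz$ be the activity measure on molecules. Let $\Delta$ be the supremum, over $(y,m)\in\mathcal C$, of the four quantities
\begin{equation}\label{eq:Delta}
|\beta-1|,\qquad|z_1-y|,\qquad\sum_{1<n<N}z_n,\qquad\sup_{A,A'}\Big|\iint A\,(b-\bar b)\,A'\dd z\dd z\Big| .
\end{equation}
Here $A$ is a function of the first molecule and $A'$ of the second. Each is bounded by $1$ and supported in one cell.

\begin{lemma}\label{lem:Delta}
For fixed $a$ and $\mathcal C$, the number $\Delta$ can be made arbitrarily small by taking $M$ large, $\xi$ small, and then $\delta$ small.
\end{lemma}

\begin{proof}
We have $z_1\to y$ as $N\to\infty$. For fixed $M$, the number $e^E$ is a constant times $\delta^{-2d/N}$. Hence, as $\delta\to0$, we have $\beta\to1$ by \eqref{eq:coords}, and $z_n=O(\delta^{d(n-1)(1-n/N)})\to0$ for $1<n<N$.

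For the last quantity it now suffices to consider the sizes $1$ and $N$. Let $r$ be the distance between the centers. Outside a set of $r$ of measure $O(\delta/\xi)$, the potential takes the same value on all pairs of particles from the two molecules. For such $r$ we have $b=\bar b$ unless $a<r<1$. In that range, up to an error tending to zero uniformly,
\[
b=\begin{cases}1&\text{for sizes }(1,1),\\ \mathbf 1_{r\text{ open}}&\text{for sizes }(1,N),\\ q^{-1}\mathbf 1_{r\text{ open}}&\text{for sizes }(N,N).\end{cases}
\]
So, up to a small error in $L^1$, $b-\bar b$ is a bounded multiple of the convolution kernel
\[
G(x):=(\mathbf 1_{|x|\text{ open}}-q)\,\mathbf 1_{a<|x|<1}.
\]
By Plancherel's theorem, it remains to see that $\sup_k|\hat G(k)|\to0$ as $\xi\to0$. On bounded sets of $k$ this holds because $G\to0$ weakly. For large $k$, the decay of the Fourier transform of the sphere gives $|\hat G(k)|\le C(a|k|)^{-(d-1)/2}$, uniformly in $\xi$.
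\end{proof}

We apply this through the counting argument of \cite{ls}. Consider a product of a bounded number of factors $b$, over distinct pairs of molecules, and replace them by $\bar b$ one at a time. In each step, fix all molecules except the two involved. The remaining factors then have the form $AA'$, so the integral changes by $O(\Delta)$. When all pairs join a cell $Q$ to a cell $Q'$, the integrand may also contain a bounded function of the configuration in $Q$ and one of the configuration in $Q'$.

\begin{lemma}\label{lem:pressure}
For fixed $a$ and $\mathcal C$, the pressure of the potential $v$ converges to $\bar P$, uniformly on $\mathcal C$, as $\Delta\to0$.
\end{lemma}

\begin{proof}
In a fixed cube the number of molecules is bounded, so the two partition functions differ by $O(\Delta)$. In both systems the activities, the Boltzmann factors, the range and the occupation of a cell are bounded independently of $M,\xi,\delta$. Hence the finite-volume pressure in a cube of side $L$ is within $C_a/L$ of its limit.
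\end{proof}

\subsection{Analyticity}

\begin{proposition}\label{prop:analytic}
There is $p_0=p_0(d)>0$ with the following property. Given $\mathcal C$, let $a$ be small enough. Then there is $\epsilon_a>0$ such that the following holds whenever $\Delta\le\epsilon_a$, $N^2\epsilon\le\epsilon_a$, $R\ge1$, and $\tau$ is small depending on $v$. For all $\theta\in\Theta_\tau$, the pressure of \eqref{eq:H} is real analytic near every point of $\mathcal C$ at which
\begin{equation}\label{eq:minority}
\big(e^{z'|Q|}-1\big)\,e^{-(1-q)z|Q|}\le p_0/2
\end{equation}
holds for $(z,z')=(y,e^m)$ or for $(z,z')=(e^m,y)$.
\end{proposition}

\begin{proof}
We expand around independent cells. Call the size corresponding to $z$ the majority size.

\emph{Single cells.} Give each cell the Gibbs distribution of the gas of molecules in that cell alone, with the factors $b$. Let $\E$ be the expectation for the product of these distributions. Call a cell \emph{bad} if it contains a molecule that is not of the majority size, or whose center is within $a$ of the boundary of the cell.

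For the mixture with $a=0$, the left side of \eqref{eq:minority} bounds the probability of being bad. Taking $a$ small, and then $\Delta$ small, a cell is bad with probability at most $p_0$.

\emph{Bonds.} For a pair $e=\{Q,Q'\}$ of distinct cells within distance $2$, write the product of the factors $b$ between them as $1+f_e+g_e$, where $1+f_e$ is the product of the factors $\bar b$. Then $|f_e|\le1$, and $f_e=0$ unless $Q$ or $Q'$ is bad. Also $|g_e|\le C_a$, and by the counting argument
\begin{equation}\label{eq:cut}
\big|\E[A(\omega_Q)\,g_e\,A'(\omega_{Q'})]\big|\le\gamma\,\|A\|_\infty\|A'\|_\infty
\end{equation}
for any prescribed $\gamma\in(0,1)$, once $\Delta$ is small.

The Boltzmann factor of $-J$ and of the correction in \eqref{eq:H} is a product $\prod_X(1+t_X)$ over sets $X$ of at most three cells, with
\[
\sup_Q\sum_{X\ni Q}\|t_X\|_\infty\le C_aN^2\epsilon+C(v)\tau .
\]
Since $v$ is bounded where it is finite, a small complex change of $(\beta,\lambda)$ can also be included in the $t_X$. It adds an arbitrarily small amount to this bound.

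\emph{Weights.} Expanding all the products gives a gas of polymers. A polymer is a connected collection of bonds, consisting of sets $\Gamma_1,\Gamma_2,\Gamma_3$ of the three types, with $\Gamma_1\cap\Gamma_2=\emptyset$. Its weight is
\[
w=\E\Big[\prod_{e\in\Gamma_1}f_e\prod_{e\in\Gamma_2}g_e\prod_{X\in\Gamma_3}t_X\Big].
\]
We bound $w$ in two ways. Below, $c$ and $C$ depend only on $d$. Put $W:=C_a^{|\Gamma_2|}\prod_{X\in\Gamma_3}\|t_X\|_\infty$, with $C_a\ge1$.

First, $\Gamma_1$ contains at least $c|\Gamma_1|$ disjoint bonds, and each must contain a bad cell. So
\[
|w|\le(2p_0)^{c|\Gamma_1|}\,W .
\]
Second, at most $C|\Gamma_3|$ bonds of $\Gamma_2$ meet a set of $\Gamma_3$. From the others, select a fixed fraction at mutual distances greater than $2$. Condition on all cells outside the selected bonds. The expectation then factorizes over the selected bonds, and each factor has the form \eqref{eq:cut}. So
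\[
|w|\le\gamma^{c|\Gamma_2|-C|\Gamma_3|}\,W .
\]
By the geometric mean of the two bounds, $|w|$ is at most a product over the bonds of the polymer, with factors
\[
(2p_0)^{c/2},\qquad C_a\gamma^{c/2},\qquad\gamma^{-C/2}\|t_X\|_\infty
\]
for the three types.

Choose $p_0$ depending on $d$, then $a$, then $\gamma$, then $\epsilon_a$ and $\tau$. The sum of these factors over all bonds containing a given cell is then as small as we wish. Bonds contain at most three cells, so the usual summation over trees shows that the polymers containing a given cell satisfy $\sum|w|e^{\#\text{cells}}\le1$. This is the convergence condition of Koteck\'y and Preiss \cite{kp}. The finite-volume pressures are therefore analytic and uniformly bounded in a fixed complex neighborhood, and Vitali's theorem completes the proof.
\end{proof}

\subsection{Deduction of Theorem \ref{thm:main}}

\paragraph{Choice of the region}
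Choose $0<y_0<Z$ and $m_-\le m_*-1$ so small, and $m_+\ge m_*+1$ so large, that \eqref{eq:minority} holds on the three sides $y=y_0$ and $m=m_\pm$ of the rectangle
\[
[y_0,Z]\times[m_-,m_+].
\]
On the side $m=m_-$ we use $z'=e^m$, and on the other two we use $z'=y$. Let $\mathcal C$ be this rectangle enlarged by $1$ in the direction of $m$. The region $D$ will be the image of the rectangle under \eqref{eq:coords}, with $T_0$ and $T_1$ corresponding to $y_0$ and $Z$.

\paragraph{Choice of the potential}
Fix $a\le a_0$ as in Proposition \ref{prop:analytic}. By Lemma \ref{lem:kink}, the one-sided derivatives of $\bar P(Z,\cdot)$ at $m_*$ can be written as $r_*\pm g$ with $g>0$. We take $\epsilon=\bar\epsilon/N^2$, where $\bar\epsilon\le\epsilon_a$ is fixed now, small in terms of $a$ and $g$. Next we use Lemma \ref{lem:Delta} to choose $M,\xi,\delta$ with $\Delta$ small in terms of $\bar\epsilon$. The parameters $R$ and $\tau$ are chosen last. Item 1 follows from Proposition \ref{prop:analytic}.

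\paragraph{A miscibility gap at $T_1$}
On the isotherm $y=Z$, regard all pressures as functions of $m$. By \eqref{eq:coords}, their slopes are densities divided by $N$. Put $\rho_*:=Nr_*$ and $\bar\alpha:=N^2\alpha$. The number $\bar\alpha$ lies between two fixed multiples of $\bar\epsilon$. In these variables, condition \eqref{eq:nonconvex} reads
\begin{equation}\label{eq:check}
P_0(x+h)-P_0(x)-r_*h-\frac{h^2}{2\bar\alpha}>0,\qquad x=m+\bar\alpha r_* .
\end{equation}
Take $h=\bar\alpha g$ if $x\ge m_*$, and $h=-\bar\alpha g$ otherwise. For small $\bar\epsilon$ and $m\in[m_-,m_+]$, both $x$ and $x+h$ lie in the range of $\mathcal C$. With $\bar P(Z,\cdot)$ in place of $P_0$, convexity shows that the left side of \eqref{eq:check} is at least $\bar\alpha g^2/2$. By Lemma \ref{lem:pressure}, \eqref{eq:check} holds when $\Delta$ is small. Proposition \ref{prop:gap} then provides $R$ and $\tau$ such that $\rho_*\notin\cR$ for all $m\in[m_-,m_+]$.

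The pressures $P$ and $P_0$ differ by at most $C_a\bar\epsilon+C(v)\tau$. So we may assume that $|P-\bar P|<g/2$ on the isotherm. Then
\[
P(m_+)-P(m_+-1)>r_*>P(m_-+1)-P(m_-).
\]
Hence there is $m\in(m_-,m_+)$ at which $\rho_-\le\rho_*\le\rho_+$. Since $\rho_*\notin\cR$, this is a miscibility gap.

\paragraph{The critical temperature}
Let $\mathcal T$ be the set of $T\in[T_0,T_1]$ at which $D$ contains a miscibility gap. By Item 1, there are no gaps on the sides $\lambda=\lambda_\pm(T)$, and none for $T$ near $T_0$. By Theorem \ref{thm:stable}, $\mathcal T$ is therefore open in $[T_0,T_1]$, and it contains $T_1$. So
\[
T_c:=\max\big([T_0,T_1]\setminus\mathcal T\big)
\]
lies in $(T_0,T_1)$ and satisfies Item 2.

At every point of the isotherm $T=T_c$ of $D$ we have $\cR=[\rho_-,\rho_+]$. If alternative (b) fails, then $\rho_-=\rho_+$ along this isotherm, and \eqref{eq:vanish} follows from the upper semicontinuity of $\rho_+-\rho_-$. Any accumulation point of miscibility gaps in $D$ as $T\downarrow T_c$ is then a critical point. Finally, for almost every $\theta$ the sets $\cR$ are finite, by Theorem \ref{thm:stable}, and this excludes (b). \qed

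\end{document}
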